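# The Yamabe problem in indefinite signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Yamabe problem on closed manifolds has a negative answer in every indefinite signature and every dimension $n\ge3$. Conformal classes with no metric of constant scalar curvature fill an open subset of each component of the space of metrics. They are generic among the classes all of whose null geodesics are incomplete, and they accumulate in the $C^\infty$ topology at the standard class of $S^p\times S^q$. For quotients of the Einstein cylinder we give a necessary and sufficient condition in terms of the holonomy.

**Contents**

Introduction
§1. An obstruction supported in a ball
§2. Criterion for quotients of the Einstein cylinder
§3. Metrics with no complete null geodesic
§4. The cokernel of the Laplacian
§5. Generic non-existence

## Introduction

Let $(M,g)$ be a pseudo-Riemannian manifold of signature $(p,q)$ and dimension $n=p+q\ge3$. All metrics are smooth. We call $g$ *solvable* if it is conformal to a metric of constant scalar curvature. Write $R_g$ for the scalar curvature and $\Delta_g=\operatorname{div}\operatorname{grad}$, and put
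$$L_g=-\Delta_g+c_nR_g,\qquad c_n=\frac{n-2}{4(n-1)},\qquad \alpha=\frac{n+2}{n-2}.$$
Then $g$ is solvable if and only if there are a smooth function $u>0$ and a constant $c$ with
$$L_gu=c\,u^\alpha. \tag{0.1}$$

Every Riemannian metric on a closed manifold is solvable, by the work of Yamabe, Trudinger, Aubin and Schoen (see [9]). This paper concerns the same question for **closed** manifolds with $p,q\ge1$, where (0.1) is hyperbolic or ultrahyperbolic.

Nardmann [13] constructed indefinite metrics with prescribed scalar curvature in great generality, without fixing the conformal class. Ginoux [4] and Kong–Liu [7] studied (0.1) on globally hyperbolic spacetimes. These are never compact, and there the equation is a Cauchy problem. In dimension two the answer is known to be negative, since a Lorentzian torus with an incomplete null geodesic is not conformal to a flat one (see Carrière–Rozoy [2]). We are not aware of an earlier answer for closed manifolds with $n\ge3$.

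From now on $p,q\ge1$. Our first result applies to every manifold.

**Theorem A** (open sets of unsolvable metrics; see Theorem 1.1). *Every metric of signature $(p,q)$ can be deformed, inside any given ball and through metrics of the same signature, to a metric which has a $C^2$-neighbourhood consisting of unsolvable metrics.*

The deformation in Theorem A is large, so one might still hope for existence in conformally flat classes, or near the model spaces $S^p\times S^q$. The next two theorems show that both hopes fail.

Let $\widetilde E=S^{n-1}\times\mathbb R$ be the Einstein cylinder. Its conformal group maps onto $O(n,2)$.

**Theorem B** (the criterion for quotients of $\widetilde E$; see Theorem 2.2). *Let $\Gamma$ act freely, properly discontinuously and conformally on $\widetilde E$. Then the conformal class of $\Gamma\backslash\widetilde E$ contains a metric of constant scalar curvature if and only if the image of $\Gamma$ in $O(n,2)$ is relatively compact.*

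This gives explicit real analytic, conformally flat, unsolvable metrics on $S^{n-1}\times S^1$ which converge to the product metric (Corollary 2.5).

For a closed manifold $M$, let $\mathcal I(M)$ be the set of metrics of signature $(p,q)$ for which every non-constant null geodesic is incomplete.

**Theorem C** (generic non-existence; see Theorems 3.2 and 5.1).

1) *The set $\mathcal I(M)$ is open in the $C^1$ topology, and the solvable metrics form a meagre subset of it in the $C^\infty$ topology.*

2) *The standard metric of $S^p\times S^q$ lies in the $C^\infty$ closure of $\mathcal I(S^p\times S^q)$. Hence it is a $C^\infty$ limit of unsolvable metrics.*

The three theorems rest on three different obstructions. In §1 we construct two test functions which force opposite signs on $c$. In §2 we attach to a solution a linear form on $\mathfrak o(n,2)$, and show by integration over a light cone that it vanishes nowhere on the minimal nilpotent orbit. In §3 we characterize $\mathcal I(M)$ by an escape function, and construct one near $S^p\times S^q$ by means of the conformal group. In §4 we prove that on $\mathcal I(M)$ the linearization of (0.1) has finite dimensional kernel and infinite dimensional cokernel. Section 5 completes the proof of Theorem C and ends with a conjecture.

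## §1. An obstruction supported in a ball

**1.1.** In this section $M$ need not be compact.

**Theorem 1.1.** *Let $g$ have signature $(p,q)$, and let $B\subset M$ be a coordinate ball. There are a compact set $C\subset B$ and a path of metrics $g_\tau$ $(0\le\tau\le1)$, starting at $g$ and equal to $g$ outside $C$, with the following property. For every metric sufficiently $C^2$-close to $g_1$ on $C$, the equation (0.1) has no positive solution on $B$, for any $c\in\mathbb R$.*

We prove this in §1.3, after a computation on a collar.

**1.2.** Let $\Sigma$ be a closed $(n-1)$-manifold with a global coframe $\theta^1,\dots,\theta^{n-1}$. Fix signs $\varepsilon,\varepsilon_1,\dots,\varepsilon_{n-1}$. For $k,\delta>0$ we define a metric on $\Sigma\times[-3,3]$ by
$$g_{k,\delta}=\varepsilon\delta^2ds^2+\gamma_s,\qquad
\gamma_s=\varepsilon_1e^{2ks}(\theta^1)^2+\varepsilon_2e^{-2ks}(\theta^2)^2+\sum_{i\ge3}\varepsilon_i(\theta^i)^2. \tag{1.2.1}$$
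Let $\phi=\cos^4s$ for $|s|\le\pi/2$, and $\phi=0$ otherwise. This is a $C^3$ function.

**Lemma 1.2.** *One can choose $k$ and $\delta$ so that, for every metric $g'$ sufficiently $C^2$-close to $g_{k,\delta}$,*
$$-\varepsilon L_{g'}\phi>0\qquad\text{on } |s|<\pi/2 .$$

*Proof.* A metric $\varepsilon\,d\tau^2+\gamma_\tau$ has scalar curvature
$$R_{\gamma_\tau}-\varepsilon\bigl(2\operatorname{tr}\partial_\tau S+(\operatorname{tr}S)^2+\operatorname{tr}S^2\bigr),\qquad S=\tfrac12\gamma_\tau^{-1}\partial_\tau\gamma_\tau .$$
For (1.2.1), with $\tau=\delta s$, we have $\operatorname{tr}S=0$ and $\operatorname{tr}S^2=2k^2\delta^{-2}$. The volume density of $\gamma_s$ does not depend on $s$. Hence
$$-\varepsilon\delta^2L_{g_{k,\delta}}\phi=\phi''+c_n\bigl(2k^2-\varepsilon\delta^2R_{\gamma_s}\bigr)\phi .$$
Choose $k$ with $2c_nk^2=17$, and then $\delta$ with $c_n\delta^2|R_{\gamma_s}|\le1$. On $|s|\le\pi/2$ we have $\phi''=12\cos^2s-16\cos^4s$, so the right side is at least $12\cos^2s$.

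The functions $\phi,\phi',\phi''$ are all $O(\cos^2s)$, and the coefficients of $L_{g'}$ depend continuously on the 2-jet of $g'$. The lemma follows. ∎

**1.3. Proof of Theorem 1.1.** Choose two disjoint embedded copies of $S^1\times D^{n-1}$ in $B$. Let $C_+$ and $C_-$ be disjoint two-sided collars of their boundaries, and put $C=C_+\cup C_-$.

Fix $\varepsilon=\pm$ and write $C_\varepsilon=\Sigma\times[-3,3]$. Take a $g$-orthonormal frame $e_1,\dots,e_n$ on $B$, numbered so that $g(e_n,e_n)=\varepsilon$, and put $\varepsilon_i=g(e_i,e_i)$.

The components of $\partial_s$ in this frame define a map $C_\varepsilon\to\mathbb R^n\setminus\{0\}$. By the Poincaré–Hopf theorem its degree on $\Sigma$ is $\pm\chi(S^1\times D^{n-1})=0$, so it is null-homotopic. Lift a null-homotopy through the fibration $GL(n,\mathbb R)\to\mathbb R^n\setminus\{0\}$. This deforms the frame over $C_\varepsilon$ to a frame whose last vector is $\partial_s$.

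We continue the deformation in three steps:

i) subtract multiples of $\partial_s$ from the other vectors, until they are tangent to the slices $\Sigma\times\{s\}$;

ii) make these vectors independent of $s$, by contracting $[-3,3]$ to $0$;

iii) multiply the vectors by positive functions, until the frame is orthonormal for (1.2.1), with $k,\delta$ as in Lemma 1.2.

Each frame in the homotopy defines a metric of signature $(p,q)$, if we declare it orthonormal with the original signs. Multiply the homotopy parameter by a cut-off function of $s$ which equals $1$ on $[-2,2]$ and $0$ near $\pm3$. Doing this on both collars gives the path $g_\tau$.

Let $g'$ be close to $g_1$, and let $\phi_\pm$ be the functions of Lemma 1.2 on $C_\pm$. If $u>0$ solves (0.1) for $g'$ on $B$, then
$$c\int u^\alpha\phi_\pm\,dv_{g'}=\int u\,L_{g'}\phi_\pm\,dv_{g'} .$$
The upper sign gives $c<0$ and the lower sign gives $c>0$. This is a contradiction. ∎

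## §2. Criterion for quotients of the Einstein cylinder

**2.1.** We first recall the conformal model in general signature. Let $V=\mathbb R^{p+1,q+1}$, with form $\langle\ ,\ \rangle$, and let $G=O(p+1,q+1)$, with Lie algebra $\mathfrak g$. The submanifold $S^p\times S^q\subset V$ carries the *standard metric*
$$g_0=g_{S^p}-g_{S^q}.$$
It meets each ray of the null cone once, so $G$ acts on it, and the action is conformal.

**Fact 2.1** (Liouville's theorem; see [8]). *For $n\ge3$, every conformal diffeomorphism between connected open subsets of $S^p\times S^q$ is the restriction of a unique element of $G$.*

We identify $Y\in\mathfrak g$ with the vector field which it induces. Its value at $z$ is the projection of $Yz$ to $T_z(S^p\times S^q)$ along $z$. For $A\in V$ put $\ell_A(z)=\langle A,z\rangle$. The element $z\mapsto\langle B,z\rangle A-\langle A,z\rangle B$ of $\mathfrak g$ is then the vector field
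$$Y_{A,B}=\ell_B\operatorname{grad}\ell_A-\ell_A\operatorname{grad}\ell_B. \tag{2.1.1}$$

**2.2.** For the rest of this section $(p,q)=(n-1,1)$. We write points of $S^{n-1}\times S^1$ as $z=(\omega,\cos t,\sin t)$. The universal cover is $\widetilde E=S^{n-1}\times\mathbb R$, with $g_0=g_{S^{n-1}}-dt^2$. Let $\widetilde G$ be its conformal group. Fact 2.1 gives a surjective homomorphism
$$\operatorname{pr}\colon\widetilde G\to G=O(n,2).$$

**Theorem 2.2.** *The following three conditions on a subgroup $\Gamma\subset\widetilde G$ are equivalent:*

i) *$\Gamma$ preserves a metric of constant scalar curvature conformal to $g_0$.*

ii) *$\operatorname{pr}(\Gamma)$ is relatively compact in $G$.*

iii) *$\Gamma$ is conjugate in $\widetilde G$ to a group of isometries of $g_0$.*

Every compact subgroup of $G$ is conjugate into $O(n)\times O(2)$, so (ii) implies (iii). Since $R_{g_0}$ is constant, (iii) implies (i). The implication (i) ⇒ (ii) will be proved in §2.4.

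**2.3.** Let $\hat g=\sigma^{-2}g_0$ have constant scalar curvature on $\widetilde E$, and let $Z$ be its trace-free Ricci tensor. By the contracted Bianchi identity, $Z$ is divergence free. Since each $Y\in\mathfrak g$ is conformal, the 1-form $Z(Y,\cdot)$ is divergence free as well. Thus
$$\beta_Y=\iota_{Z(Y,\cdot)^\sharp}\operatorname{vol}_{\hat g}$$
is a closed $(n-1)$-form. We define a linear form on $\mathfrak g$ by
$$\mu_{\hat g}(Y)=\int_{S^{n-1}\times\{0\}}\beta_Y .$$
This is the flux which appears in the Riemannian identities of Bourguignon–Ezin [1] and Schoen [15].

A diffeomorphism acts on $H_{n-1}(\widetilde E)\simeq\mathbb Z$ by $\pm1$. Hence
$$|\mu_{\gamma^*\hat g}(\gamma^*Y)|=|\mu_{\hat g}(Y)|\qquad(\gamma\in\widetilde G). \tag{2.3.1}$$
Put
$$\mathcal O=\{Y_{A,B}: A,B\text{ span a totally isotropic 2-plane}\}.$$

**Lemma 2.3.** *$\mu_{\hat g}(Y)\ne0$ for every $Y\in\mathcal O$.*

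*Proof.* By Witt's theorem $G$ acts transitively on $\mathcal O$. In view of (2.3.1), it suffices to treat one element $Y=Y_{A,B}$ and all metrics $\hat g$. We take
$$\ell_A=\cos t-\omega_1,\qquad \ell_B=\sin t-\omega_2 .$$

Write $\omega=(\cos r,\ \theta\sin r)$ with $0\le r\le\pi$ and $\theta\in S^{n-2}$. Apply Stokes' theorem to the family of hypersurfaces $t=\tau r$, $0\le\tau\le1$. The faces $r=0$ and $r=\pi$ map to curves, and contribute nothing. So $\mu_{\hat g}(Y)$ equals the integral of $\beta_Y$ over the light cone $t=r$.

Put $K=\partial_t+\partial_r$. On the light cone,
$$\ell_A=0,\qquad \operatorname{grad}\ell_A=(\sin r)K,\qquad \ell_B=(1-\theta_1)\sin r .$$
Hence $Y=(1-\theta_1)(\sin^2r)K$ there. Up to a fixed sign, the pull-back of $\beta_Y$ is
$$\sigma^{2-n}Z(Y,K)\,\sin^{n-2}r\,dr\,d\theta .$$

The integral curves of $K$ are affinely parametrized null geodesics of $g_0$, and $\operatorname{Ric}_{g_0}(K,K)=n-2$. Denote the derivative along $K$ by a prime. The conformal transformation law of the Ricci tensor gives
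$$Z(K,K)=\operatorname{Ric}_{\hat g}(K,K)=(n-2)\,\frac{\sigma''+\sigma}{\sigma}.$$
Set $w=\sigma^{-1}\sin r$. Then $(\sigma''+\sigma)\sin r=-(\sigma^2w')'$, and $w$ vanishes at $r=0,\pi$. Therefore
$$\begin{aligned}
\pm\mu_{\hat g}(Y)&=-(n-2)\int_{S^{n-2}}\int_0^\pi(1-\theta_1)\,w^{n-1}(\sigma^2w')'\,dr\,d\theta\\
&=(n-1)(n-2)\int_{S^{n-2}}\int_0^\pi(1-\theta_1)\,w^{n-2}\sigma^2(w')^2\,dr\,d\theta .
\end{aligned}$$
The last integral is positive, because $w>0$ for $0<r<\pi$ and $w$ is not constant in $r$. ∎

*Remark.* In the language of field theory, Lemma 2.3 is the positivity of the null momentum of a conformally coupled scalar field. The sign of the scalar curvature plays no role.

**2.4. Proof of (i) ⇒ (ii) in Theorem 2.2.** Let $\hat g$ be the invariant metric. The set $\mathcal O$ is a cone with compact base, since the isotropic Grassmannian is compact. By Lemma 2.3 there is $C>0$ with
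$$C^{-1}|Y|\le|\mu_{\hat g}(Y)|\le C|Y|\qquad(Y\in\mathcal O).$$
By (2.3.1) we obtain $|\operatorname{Ad}(\operatorname{pr}\gamma)Y|\le C^2|Y|$ for all $\gamma\in\Gamma$ and $Y\in\mathcal O$.

The orbit $\mathcal O$ spans $\mathfrak g$, because $\mathfrak g$ is simple. Hence $\operatorname{Ad}(\operatorname{pr}\Gamma)$ is a bounded group. The adjoint representation of $G$ has finite kernel and closed image, so $\operatorname{pr}(\Gamma)$ is relatively compact. ∎

**2.5.** Let $X\in\mathfrak o(n,2)$ satisfy $|dt(X)|<1$ everywhere. We define a real analytic Lorentzian metric on $S^{n-1}\times S^1$ by
$$g_X(v,v)=g_0\bigl(v+dt(v)X,\ v+dt(v)X\bigr).$$

**Corollary 2.5.** *The metric $g_X$ is conformally flat. It is solvable if and only if the one-parameter group $\exp(\mathbb RX)$ is relatively compact in $O(n,2)$.*

*Proof.* Let $\psi_s$ be the flow of $X$ on $\widetilde E$, and put $\Phi(x)=\psi_{t(x)}(x)$. On each flow line $\Phi$ is given by $s\mapsto s+t(\psi_sx)$. The derivative $1+dt(X)$ of this map lies between two positive constants, so $\Phi$ is bijective. Moreover
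$$d\Phi_x(v)=d\psi_{t(x)}\bigl(v+dt(v)X\bigr).$$
Thus $\Phi$ is a conformal diffeomorphism from $(\widetilde E,g_X)$ to $(\widetilde E,g_0)$.

It conjugates the deck transformation $T\colon t\mapsto t+2\pi$ to $T\psi_{2\pi}$, and $\operatorname{pr}(T\psi_{2\pi})=\exp(2\pi X)$. Now apply Theorem 2.2. ∎

For example, by (2.1.1) the vector field
$$X=\omega_1\cos t\,\partial_t+\sin t\operatorname{grad}\omega_1$$
generates a boost. Hence $g_{sX}$ is unsolvable for all $0<|s|<1$.

## §3. Metrics with no complete null geodesic

**3.1.** From now on $M$ is closed. We fix an auxiliary Riemannian norm $|\cdot|$ on $T^*M$. For a metric $g$ put
$$\wp(\zeta)=g^{-1}(\zeta,\zeta),\qquad \mathcal N=\{\zeta\in T^*M\setminus0:\wp(\zeta)=0\}.$$
The integral curves in $\mathcal N$ of the Hamiltonian vector field $H_\wp$ project to the non-constant null geodesics. An *escape function* for $g$ is a smooth real function $a$ on $T^*M\setminus0$, positively homogeneous of degree one, such that $H_\wp a>0$ on $\mathcal N$.

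**Lemma 3.1.** *The following three conditions are equivalent:*

i) *$g\in\mathcal I(M)$.*

ii) *$|\zeta|$ is unbounded on every maximal integral curve of $H_\wp$ in $\mathcal N$.*

iii) *$g$ has an escape function.*

*In particular, $\mathcal I(M)$ is $C^1$-open and stable under conformal changes.*

The step (ii) ⇒ (iii) adapts the arguments of Mañé [11] and Lewowicz [10] for quasi-Anosov maps.

*Proof.* A bounded integral curve is complete, so (i) implies (ii).

Assume (ii). Let $\varphi_t$ be the flow of $|\zeta|^{-1}H_\wp$ on $T^*M\setminus0$. It commutes with positive dilations and is therefore complete. By compactness there is $T>0$ such that
$$\max_{|t|\le T}|\varphi_t\zeta|\ge2|\zeta|\qquad(\zeta\in\mathcal N).$$
Put $m_k=\max_{|t|\le kT}|\varphi_t\zeta|$. Then $m_k\ge2m_{k-1}$. So $m_k\ge2^k|\zeta|$, and $m_k$ is attained within distance $T$ of $\pm kT$.

Over a time interval of length $T$ the norm changes by a bounded factor. Hence for $S=kT$, with $k$ large,
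$$|\varphi_S\zeta|+|\varphi_{-S}\zeta|-2|\zeta|>0\qquad(\zeta\in\mathcal N).$$
The left side is the derivative along $\varphi_t$ of
$$a(\zeta)=\int_0^S\bigl(|\varphi_t\zeta|-|\varphi_{-t}\zeta|\bigr)\,dt .$$
This proves (iii).

Assume (iii). Along an integral curve of $H_\wp$ in $\mathcal N$, homogeneity gives $\dot a\ge\delta|\zeta|^2\ge\delta'a^2$, with $\delta,\delta'>0$. In particular $a$ is non-zero at some time. The differential inequality then prevents the curve from existing for all positive time (if $a>0$) or for all negative time (if $a<0$). This proves (i).

The last assertion is immediate from (iii). ∎

*Example.* The Hopf manifold $(\mathbb R^{p,q}\setminus\{0\})/(x\sim2x)$, with its flat conformal class, satisfies (ii). Indeed, the covector is constant along a null line, and its dilation invariant norm is proportional to $|x|$.

**3.2.** On $S^p\times S^q$ all null geodesics of the standard metric are periodic. Nevertheless we have:

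**Theorem 3.2.** *There is a smooth family of metrics $g_\epsilon$ on $S^p\times S^q$, passing through the standard metric $g_0$, such that $g_\epsilon\in\mathcal I(S^p\times S^q)$ for all small $\epsilon>0$.*

The proof, given in §3.4, uses the method of averaging along closed geodesics (see Weinstein [16], and Guillemin [6] for null geodesics).

**3.3.** Write a covector on $S^p\times S^q$ as $\zeta=(\xi,\eta)$, so that $\wp=|\xi|^2-|\eta|^2$. The flow of $H_\wp$ on $\mathcal N$ has least period $T(\zeta)=\pi/|\xi|$. For a function $f$ we put
$$If(\zeta)=\int_0^{T(\zeta)}f\bigl(\exp(sH_\wp)\zeta\bigr)\,ds\qquad(\zeta\in\mathcal N).$$

Choose $X\in\mathfrak g$ which is a symmetric matrix, and whose non-zero eigenvalues are the simple eigenvalues
$$\pm1,\ \pm2,\ \dots,\ \pm(\min(p,q)+1).$$
The form $\langle\ ,\ \rangle$ is then definite on $\ker X$.

Let $a_0(\zeta)=\zeta(X)$. The flow $\Phi_t$ of $H_{a_0}$ is the cotangent lift of $\exp(tX)$. Since $X$ is conformal, $\Phi_t^*\wp=e_t\wp$ for positive functions $e_t$ on $S^p\times S^q$. We set
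$$m=\partial_te_t|_{t=0},\qquad \mathcal D=H_{a_0}-m .$$
The operator $\mathcal D$ preserves fibrewise quadratic forms, and $\mathcal D\wp=0$.

**Lemma 3.3.** *$I(\mathcal D^2|\xi|^2)>0$ on $\mathcal N$.*

*Proof.* On $\mathcal N$ we have $\Phi_t^*H_\wp=e_tH_\wp$. Hence $(If)\circ\Phi_t=I(e_t^{-1}\Phi_t^*f)$. Differentiating in $t$ gives $I\mathcal Df=H_{a_0}If$. Since $I(|\xi|^2)=\pi|\xi|$, we obtain
$$I(\mathcal D^2|\xi|^2)=\pi\,H_{a_0}^2|\xi|. \tag{3.3.1}$$

Write a covector at $z$ as $\zeta=\langle v,\cdot\rangle$ with $v\in T_z(S^p\times S^q)\subset V$. Then $\zeta(Y)=\langle Yz,v\rangle$ for $Y\in\mathfrak g$. Thus
$$\zeta\longmapsto\kappa=z\wedge v\in\Lambda^2V\simeq\mathfrak g^*$$
is the moment map, and so it is $G$-equivariant.

For $\zeta\in\mathcal N$, the vectors $z,v$ span a totally isotropic plane. For the Euclidean inner product they are orthogonal, with $|z|^2=2$ and $|v|^2=2|\xi|^2$. Hence $|\kappa|=2|\xi|$. Since $X$ acts symmetrically on $\Lambda^2V$,
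$$2H_{a_0}^2|\xi|=\frac{d^2}{dt^2}\Big|_{t=0}|e^{tX}\kappa|
=\frac{2|X\kappa|^2}{|\kappa|}-\frac{(X\kappa\cdot\kappa)^2}{|\kappa|^3}\ \ge\ \frac{|X\kappa|^2}{|\kappa|}.$$

Suppose $X\kappa=0$. Then the isotropic plane is $X$-stable, and $X$ has trace zero on it. So it is spanned by eigenvectors with eigenvalues $\lambda$ and $-\lambda$. For $\lambda\ne0$ these two eigenlines pair non-trivially, and for $\lambda=0$ the eigenspace is definite. Both cases are impossible. Hence $X\kappa\ne0$, and the lemma follows from (3.3.1). ∎

**3.4. Proof of Theorem 3.2.** For small $\epsilon$, let $g_\epsilon$ be the metric whose dual quadratic form is
$$\wp_\epsilon=\wp+\epsilon\,\mathcal D|\xi|^2 .$$
Put $f=\mathcal D^2|\xi|^2$, and define on $\mathcal N$
$$b(\zeta)=-\frac1{T(\zeta)}\int_0^{T(\zeta)}s\,f\bigl(\exp(sH_\wp)\zeta\bigr)\,ds .$$
This function is smooth and homogeneous of degree one. We extend it to $T^*M\setminus0$ with the same properties.

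Integration by parts and Lemma 3.3 give $f+H_\wp b=T^{-1}If>0$ on $\mathcal N$. So $f+H_\wp b\ge\delta|\zeta|^2$ on a conic neighbourhood of $\mathcal N$, for some $\delta>0$. For small $\epsilon$ this neighbourhood contains the null cone of $\wp_\epsilon$.

Now take $a=-a_0+\epsilon b$. Since $-H_{\wp_\epsilon}a_0=H_{a_0}\wp_\epsilon=m\wp_\epsilon+\epsilon f$, we have
$$H_{\wp_\epsilon}a=m\,\wp_\epsilon+\epsilon\,(f+H_\wp b)+O(\epsilon^2|\zeta|^2).$$
For small $\epsilon>0$ this is positive where $\wp_\epsilon=0$. Thus $a$ is an escape function for $g_\epsilon$, and Lemma 3.1 applies. ∎

## §4. The cokernel of the Laplacian

**4.1.** In §§4 and 5, $g_0$ denotes an arbitrary element of $\mathcal I(M)$. We write $(\ ,\ )$ and $\|\cdot\|$ for the inner product and norm of $L^2(M,dv_{g_0})$, and $\|\cdot\|_{\pm1}$ for mutually dual norms on $H^{\pm1}$. Put
$$P=-\Delta_{g_0},\qquad D=\{w\in H^1:Pw\in L^2\}.$$
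By Friedrichs' lemma on mollifiers, $C^\infty(M)$ is dense in $D$ for the norm $\|w\|_1+\|Pw\|$.

**Theorem 4.1.** *For every $z_0\in\mathbb R$, the operator $P-z_0\colon D\to L^2$ has finite dimensional kernel, and closed range of infinite codimension.*

The proof is given in §4.4. The relation between null incompleteness and the failure of essential self-adjointness on closed manifolds was studied by Colin de Verdière–Le Bihan [3], in particular for Lorentzian surfaces.

**4.2.** We begin with a positive commutator estimate in the manner of Mourre [12]. For $g$ near $g_0$ put
$$P_g=-\frac{dv_g}{dv_{g_0}}\,\Delta_g .$$
This operator is symmetric for $(\ ,\ )$.

**Lemma 4.2.** *There are a $C^\infty$-neighbourhood $\mathcal U$ of $g_0$ and a constant $C_0$ such that*
$$\|w\|_1^2\le C_0\bigl(\|(P_g-z)w\|^2+(1+|z|)\|w\|^2\bigr) \tag{4.2.1}$$
*for all $g\in\mathcal U$, $z\in\mathbb R$ and $w\in C^\infty(M)$. For $g=g_0$ the inequality holds for all $w\in D$.*

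*Proof.* Let $a$ be an escape function for $g_0$. For a large constant $\nu$,
$$H_\wp a+\nu\,\wp^2|\zeta|^{-2}>0\qquad\text{on }T^*M\setminus0 .$$
Let $A$ and $B$ be symmetric pseudodifferential operators of orders $1$ and $0$, with principal symbols $a$ and $\nu\wp|\zeta|^{-2}$. For $g=g_0$, Gårding's inequality gives
$$\delta\|w\|_1^2\le(i[P_g,A]w,w)+\operatorname{Re}(P_gw,Bw)+C\|w\|^2$$
with $\delta>0$. The operators $[P_g,A]$ and $BP_g$ depend continuously on $g$ as maps $H^1\to H^{-1}$. So the inequality persists on a neighbourhood $\mathcal U$, with $\delta/2$ in place of $\delta$.

Since $[P_g,A]=[P_g-z,A]$, the first term on the right is at most $C\|(P_g-z)w\|\,\|w\|_1$. The second is at most $C\bigl(\|(P_g-z)w\|+|z|\,\|w\|\bigr)\|w\|$. This proves (4.2.1), and the last assertion follows by density. ∎

**4.3.** Next we produce many functions concentrated near the null cone.

**Lemma 4.3.** *There is a constant $C_1$ with the following property. For every $J\ge1$ and all sufficiently large $\lambda$ (depending on $J$), there is a $J$-dimensional space $\mathcal V\subset C^\infty(M)$ such that*
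$$\|Pv\|\le C_1\lambda\|v\|,\qquad \|v\|_{-1}\le C_1\lambda^{-1}\|v\|\qquad(v\in\mathcal V).$$

*Proof.* Since $g_0$ is indefinite, the eikonal equation $\wp(d\psi)=0$ has a real local solution with $d\psi\ne0$. Fix a non-zero cut-off function $\chi$ supported in its domain. Let $\mathcal V$ be spanned by the functions
$$\chi e^{i\lambda_j\psi},\qquad \lambda_j=\lambda(1+j/J),\quad 1\le j\le J .$$
For a fixed smooth $\chi'$ supported in $\operatorname{supp}\chi$, non-stationary phase gives
$$\Bigl\|\sum_jc_j\chi'e^{i\lambda_j\psi}\Bigr\|^2=\bigl(\|\chi'\|^2+o(1)\bigr)\sum_j|c_j|^2\qquad(\lambda\to\infty). \tag{4.3.1}$$

Put $\chi_1=2\,d\chi(\operatorname{grad}\psi)+\chi\Delta_{g_0}\psi$. By the eikonal equation,
$$P(\chi e^{i\lambda_j\psi})=(-i\lambda_j\chi_1+P\chi)\,e^{i\lambda_j\psi}.$$
Choose a vector field $W$ with $W\psi=1$ on $\operatorname{supp}\chi$. Then
$$\chi e^{i\lambda_j\psi}=\frac1{i\lambda_j}\Bigl(W(\chi e^{i\lambda_j\psi})-(W\chi)e^{i\lambda_j\psi}\Bigr).$$
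The two bounds follow from these identities and (4.3.1), since $W\colon L^2\to H^{-1}$ is bounded. The constant does not depend on $J$. ∎

**4.4. Proof of Theorem 4.1.** By (4.2.1) and Rellich's theorem, the kernel is finite dimensional and the range is closed. The orthogonal complement of the range is
$$\mathcal K=\{w\in L^2:(P-z_0)w=0\}.$$
Suppose that $\dim\mathcal K<\infty$.

Let $D_{\max}=\{w\in L^2:Pw\in L^2\}$. The operator $P-z_0$ maps $D_{\max}/(D+\mathcal K)$ injectively into $L^2/(P-z_0)D$. Hence
$$N:=\dim D_{\max}/D<\infty .$$
The symmetric operator $P$ on $C^\infty(M)$ commutes with complex conjugation. By von Neumann's theorem it has a self-adjoint extension $\widetilde P$, whose domain lies between $D$ and $D_{\max}$.

Fix an integer $m\ge1$. Take $\mathcal V$ as in Lemma 4.3, with $J=mN+1$ and $\lambda$ large. Divide $[-2C_1\lambda,2C_1\lambda]$ into $m$ disjoint intervals of equal length, and let $E_1,\dots,E_m$ be the corresponding spectral projections of $\widetilde P$.

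The condition $E_kv\in D$ consists of at most $N$ linear equations for $v$. So there is a unit vector $v\in\mathcal V$ such that $w_k:=E_kv\in D$ for all $k$. Since $\|Pv\|\le C_1\lambda$, the spectral theorem gives
$$\sum_{k=1}^m\|w_k\|^2\ge\frac34. \tag{4.4.1}$$

Apply (4.2.1) to $w_k$, with $z$ the midpoint of the $k$-th interval. For large $\lambda$ we get
$$\|w_k\|_1^2\le C_0\Bigl(\frac{4C_1^2\lambda^2}{m^2}+1+2C_1\lambda\Bigr)\|w_k\|^2\le\frac{C_2^2\lambda^2}{m^2}\|w_k\|^2,$$
where $C_2^2=5C_0C_1^2$. Therefore
$$\|w_k\|^2=(w_k,v)\le\|w_k\|_1\|v\|_{-1}\le\frac{C_1C_2}{m}\,\|w_k\| .$$
It follows that $\sum_k\|w_k\|^2\le(C_1C_2)^2/m$. The constants do not depend on $m$, so this contradicts (4.4.1) for large $m$. ∎

## §5. Generic non-existence

**5.1.** We give $\mathcal I(M)$ the $C^\infty$ topology. It is open in a Fréchet space, and hence is a Baire space.

**Theorem 5.1.** *The solvable metrics form a meagre subset of $\mathcal I(M)$. In particular the unsolvable metrics are dense in $\mathcal I(M)$.*

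Together with Lemma 3.1 and Theorem 3.2, this gives Theorem C.

In this section all functions are real valued. Put
$$\mathcal Z=\{(g,u,c)\in\mathcal I(M)\times C^\infty(M)\times\mathbb R:\ u>0,\ L_gu=cu^\alpha\}.$$

**Lemma 5.1.** *Every point of $\mathcal Z$ has a neighbourhood in $\mathcal Z$ whose projection to $\mathcal I(M)$ is nowhere dense.*

The space $\mathcal Z$ is second countable, so countably many such neighbourhoods cover it. Thus Lemma 5.1 implies Theorem 5.1. The lemma is proved in §5.3. It is a variant of Sard's theorem for maps of index $-\infty$ (cf. Quinn [14]). We argue directly, because the domain $D$ of the linearized operator depends on the metric.

**5.2.** Fix $(g_0,u_0,c_0)\in\mathcal Z$. After multiplying all metrics by $u_0^{4/(n-2)}$ and dividing all solutions by $u_0$, we may assume $u_0=1$. Then $c_0=c_nR_{g_0}$, and the linearization of (0.1) in $u$ is
$$P-z_0,\qquad z_0=(\alpha-1)c_0 .$$
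Let $k$ be the dimension of the kernel of $P-z_0$ on $D$, and let $\Pi$ be the orthogonal projection of $L^2$ onto this kernel.

The linearization of the scalar curvature at $g_0$ is
$$R'(h)=\operatorname{div}\operatorname{div}h-\Delta_{g_0}\operatorname{tr}h-\langle\operatorname{Ric},h\rangle .$$
Its principal symbol at $\zeta\ne0$ is contraction with $\wp(\zeta)g_0^{-1}-\zeta^\sharp\otimes\zeta^\sharp$. This tensor is non-zero, because its first term has rank $0$ or $n$ and its second has rank $1$. Hence $R'(R')^*$ is elliptic, where the adjoint is taken for an auxiliary Riemannian metric. So the image of $R'$ has finite codimension in $C^\infty(M)$.

By Theorem 4.1 we can therefore choose smooth symmetric tensors $h_1,\dots,h_{k+2}$ such that the functions
$$f_j=c_nR'(h_j)$$
are linearly independent modulo $(P-z_0)D$. For $s\in\mathbb R^{k+2}$ we write $h_s=\sum s_jh_j$ and $f_s=\sum s_jf_j$.

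**Lemma 5.2.** *There is a constant $C$ such that*
$$\|w\|+|s|\le C\bigl(\|(-\Delta_g-z_0)w+f_s\|+\|\Pi w\|\bigr)$$
*for all $g$ in a neighbourhood of $g_0$, all $w\in C^\infty(M)$ and all $s\in\mathbb R^{k+2}$.*

*Proof.* Otherwise there are $g_i\to g_0$ and $(w_i,s_i)$, with $\|w_i\|+|s_i|=1$, for which the expression in brackets tends to $0$. Then $\|P_{g_i}w_i\|$ is bounded, so $w_i$ is bounded in $H^1$ by Lemma 4.2.

Passing to a subsequence, we have $s_i\to s$, and $w_i\to w$ weakly in $H^1$ and strongly in $L^2$. In the limit,
$$(P-z_0)w=-f_s,\qquad \Pi w=0,\qquad \|w\|+|s|=1 .$$
The first equation shows that $w\in D$. Hence $s=0$, by the choice of the $f_j$. Then $w=\Pi w=0$, a contradiction. ∎

**5.3. Proof of Lemma 5.1.** Let $\mathcal W$ be a small neighbourhood of $(g_0,1,c_0)$ in $\mathcal Z$. Take two points $(g,u,c)$ and $(g',u',c')$ of $\mathcal W$, and put $w=u'-u$. Subtracting the two equations gives
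$$\bigl[L_gw-c\,(u'^\alpha-u^\alpha)\bigr]+\bigl[(L_{g'}-L_g)u'\bigr]=(c'-c)\,u'^\alpha .$$
Let $\eta>0$. If $\mathcal W$ is small enough, then pointwise
$$\begin{aligned}
\bigl|L_gw-c\,(u'^\alpha-u^\alpha)-(-\Delta_g-z_0)w\bigr|&\le\eta\,|w|,\\
\bigl|(L_{g'}-L_g)u'-c_nR'(g'-g)\bigr|&\le\eta\,\|g'-g\|_{C^2}.
\end{aligned}$$
Both follow from the mean value theorem. For the second, note that $L_gu$ is a smooth function of the 2-jets of $g$ and $u$, and that its derivative in $g$ at $(g_0,1)$ is $c_nR'$.

For any $s\in\mathbb R^{k+2}$, write $g'-g=h_s+e$. Apply Lemma 5.2, and choose $\eta$ so small that the terms $\eta(\|w\|+|s|)$ can be absorbed. We obtain
$$|s|\le C\bigl(\|\Pi u'-\Pi u\|+|c'-c|+\|g'-g-h_s\|_{C^2}\bigr). \tag{5.3.1}$$

Suppose that the closure of the projection of $\mathcal W$ has an interior point $g_*$. Then this closure contains $g_*+h_s$ for all $s$ in a ball $\mathcal B\subset\mathbb R^{k+2}$.

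For each $s\in\mathcal B$, choose a sequence in $\mathcal W$ whose metrics converge to $g_*+h_s$. The pairs $(\Pi u,c)$ are bounded on $\mathcal W$. So we may assume that they converge along this sequence, to a point $y(s)\in\mathbb R^{k+1}$. Passing to the limit in (5.3.1), we find
$$|s'-s|\le C\,|y(s')-y(s)|\qquad(s,s'\in\mathcal B).$$
Thus the $(k+2)$-dimensional ball $\mathcal B$ is a Lipschitz image of a subset of $\mathbb R^{k+1}$, which is impossible. This proves Lemma 5.1, and with it Theorem 5.1. ∎

**5.4.** We close with two remarks on what is not proved here.

1) (the size of $\mathcal I(M)$) An escape function generates a contact vector field on the cosphere bundle, transverse to the hypersurface $\mathcal N/\mathbb R_+$. So $g\in\mathcal I(M)$ exactly when this hypersurface is convex in the sense of Giroux [5], with transversality in the direction specified by $\wp$. We do not know whether $\mathcal I(M)$ is $C^0$-dense in the space of metrics.

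2) (complete null geodesics) We conjecture that on every closed manifold the solvable metrics are meagre among *all* metrics of a given indefinite signature. Our proof does not reach this statement, because the estimate (4.2.1) uses the escape function along every null geodesic.
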